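# UNIQUE CARTAN DECOMPOSITION FOR BERNOULLI ACTIONS OF NON-AMENABLE GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the II$_1$ factor $M=L^\infty(X)\rtimes\Gamma$ of a Bernoulli action of an **arbitrary** countable non-amenable group has a unique Cartan subalgebra, up to unitary conjugacy. This settles a conjecture of S. Popa. The same holds for every free quotient of a Bernoulli action. For these actions W$^*$-equivalence therefore coincides with orbit equivalence, and $M$ remembers the $\ell^2$-Betti numbers of $\Gamma$. The main new tool is an upper bound for the $L^4$-norms of long products of finitely supported elements of a Bernoulli crossed product.

### Contents

0. Introduction
1. Preliminaries
2. Words in local elements
3. Decay of the diagonal
4. A gradient estimate
5. Local approximation of the normalizer
6. Invariant vectors
7. Uniqueness of Cartan subalgebras and W$^*$-superrigidity

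## §0. Introduction

**0.1** Let $\Gamma\curvearrowright(X,\mu)$ be a free ergodic probability measure preserving (p.m.p.) action of a countably infinite group. Then $A=L^\infty(X)$ is a *Cartan subalgebra* of the II$_1$ factor $M=A\rtimes\Gamma$: it is maximal abelian, and it is *regular*, meaning that its normalizer generates $M$. The inclusion $A\subset M$ carries the same information as the orbit equivalence relation $\mathcal R(\Gamma\curvearrowright X)$ ([Si55], [FM77]). To recover the action from $M$, one must thus first locate $A$ inside $M$.

Building on Popa's strong rigidity theorem [Po06a, Po06b], A. Ioana did this for Bernoulli actions of ICC property (T) groups [Io11]. He showed that every Cartan subalgebra coming from a group measure space decomposition of $M$ is unitarily conjugate to $A$, and deduced that the action is W$^*$-superrigid.

Popa conjectured that neither the rigidity of $\Gamma$ nor the second group is needed: for a Bernoulli action of any non-amenable group, every Cartan subalgebra of $M$ should be unitarily conjugate to $A$ (see [Po13] and [Io18, Problem III]).

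**0.2** We prove this conjecture. Recall that a *quotient* of a Bernoulli action $\Gamma\curvearrowright(X_0,\mu_0)^\Gamma$, also called a factor of i.i.d., is its image under an equivariant measure preserving map. All probability spaces are standard.

**Theorem A.** *Let $\Gamma$ be a countable non-amenable group. Let $\Gamma\curvearrowright(X,\mu)$ be a non-trivial Bernoulli action or, more generally, a free quotient of a Bernoulli action. Denote $A=L^\infty(X)$ and $M=A\rtimes\Gamma$.*

*Then $B\prec_MA$ for every regular abelian von Neumann subalgebra $B\subset M$. In particular, every Cartan subalgebra of $M$ is of the form $uAu^*$, for a unitary $u\in M$.*

The hypothesis on $\Gamma$ is optimal. For infinite amenable $\Gamma$ the factor $M$ is hyperfinite, so it has Cartan subalgebras which are not unitarily conjugate.

**0.3** Theorem A turns the classification of these factors into a problem of ergodic theory.

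**Corollary B.** *Let $M$ be as in Theorem A, let $\Lambda\curvearrowright Y$ be any free ergodic p.m.p. action of a countable group, and let $t>0$. Then*
$$L^\infty(Y)\rtimes\Lambda\cong M^t\quad\Longleftrightarrow\quad\mathcal R(\Lambda\curvearrowright Y)\cong\mathcal R(\Gamma\curvearrowright X)^t .$$
*In this case $\beta_n^{(2)}(\Gamma)=t\,\beta_n^{(2)}(\Lambda)$ for all $n$. In particular, $M$ has trivial fundamental group if $0<\beta_n^{(2)}(\Gamma)<\infty$ for some $n$.*

An action is *W$^*$-superrigid* if every free ergodic p.m.p. action with an isomorphic crossed product is conjugate to it. It is *OE-superrigid* if the same holds for every orbit equivalent free ergodic p.m.p. action.

**Corollary C.** *An action as in Theorem A is W$^*$-superrigid if and only if it is OE-superrigid. In particular, $\Gamma\curvearrowright[0,1]^\Gamma$ is W$^*$-superrigid for every non-amenable, inner amenable group $\Gamma$ without non-trivial finite normal subgroups.*

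**0.4** Earlier work on the conjecture went in two directions.

The first concerns group measure space Cartan subalgebras. The theorem of [Io11] was extended to non-amenable ICC products of two infinite groups in [IPV13], and to mixing Gaussian actions in [Bo13]. These proofs need a source of rigidity in $\Gamma$. They also need the comultiplication given by a second crossed product decomposition, which a general Cartan subalgebra does not provide. More recently, C. Ding obtained a partial uniqueness result of this kind under a weak amenability assumption on $\Gamma$ [Di24].

The second direction, opened by N. Ozawa and Popa [OP10], treats all Cartan subalgebras. It led to classes of groups all of whose free ergodic p.m.p. actions give factors with a unique Cartan subalgebra. These include non-elementary hyperbolic groups and non-amenable free products ([PV14a], [PV14b], [Io15]). Such results rest on special features of $\Gamma$, and they fail for general non-amenable groups [CJ82].

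Our proof uses no property of $\Gamma$ other than non-amenability.

**0.5** Let us describe the method. We embed $M$ into $N=L^\infty(\mathbb T^\Gamma)\rtimes\Gamma$, and call an element of $N$ *local* if it is a finite sum $\sum f_gu_g$, with the $f_g$ trigonometric polynomials.

A regular abelian subalgebra $B$ provides many partial isometries $pu$, where $p\in B$ is a projection and $u$ normalizes $B$. Every product of these is again a partial isometry, so its $L^4$-norm is as large as that of a contraction with the same $L^2$-norm can be. The next theorem limits this behavior for local elements.

A *system* is a finite self-adjoint family of contractions $a_i$, with weights $w_i>0$, such that $\sum w_ia_i^*a_i\le1$. In 2.1 we attach to it a number $\rho(a)$. This is the largest of the norms of four averaging operators, two quadratic and two quartic in the $a_i$.

**Theorem D.** *Every system of local elements satisfies*
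$$\limsup_{k\to\infty}\Big(\sum_{i_1,\dots,i_k}w_{i_1}\cdots w_{i_k}\,\|a_{i_k}\cdots a_{i_1}\|_4^4\Big)^{1/k}\le\sqrt{8\rho(a)} .$$

The essential point is that the right side does not involve the size of the supports of the $a_i$.

The proof has two steps. First we show that the conditional expectation of $a^*a$ onto $L^\infty(\mathbb T^\Gamma)$ is, on average over long words $a$, exponentially smaller than $a^*a$. Then we differentiate $a$ along a Gaussian deformation. By the first step, only the letters near the two ends of the word contribute to the $L^4$-norm of the derivative. So the deformation is uniform in $L^4$ on long words, and this is impossible when $\rho(a)$ is small.

**0.6** To deduce Theorem A, we approximate the elements $pu$ by local ones. A fixed precision in $\|\cdot\|_2$ keeps the left side of Theorem D above $1/16$. By a convexity argument, the approximation can be chosen with $\rho(a)$ arbitrarily small, unless certain invariant vectors exist. Finally, a spectral gap argument shows that such vectors force $B\prec_MA$.

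Several ingredients have antecedents. One of our quartic operators controls the largest Fourier coefficient of a word, in the spirit of the *height* of [Io11]. The invariant vectors are variants of the weak compactness of [OP10] and of its relative form in [PV14a]. Section 6 uses Popa's spectral gap principle [Po08], the averaging over supports from [BrOz08, Section 15.3], and J. Peterson's method of passing from a subalgebra to its normalizer [Pe09]. Normal parts of biduals are used as in [DKP23]. The Gaussian gradient in $L^4$ is suggested by the theory of non-commutative Riesz transforms [JMP18].

*Organization of the paper.* Section 1 fixes the notation. Theorem D is proved in Sections 2–4. Section 5 contains the approximation argument, and Section 6 analyzes the invariant vectors. In Section 7 we derive Theorem A and its corollaries.

## §1. Preliminaries

**1.1 Conventions.** Von Neumann algebras carry a faithful normal tracial state $\tau$, and subalgebras are unital. We write $\|m\|_p=\tau(|m|^p)^{1/p}$. We denote by $(Q)_1$ the unit ball of $Q$ and by $E_Q$ the conditional expectation onto $Q$. Inner products are linear in the first variable. We use Hölder's inequality and complex interpolation for non-commutative $L^p$-spaces (see [PX03]).

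We need two facts about Popa's intertwining relation. Let $M=A\rtimes\Gamma$ and let $B\subset M$ be a von Neumann subalgebra.

- We have $B\nprec_MA$ if and only if there are unitaries $b_n\in B$ with $\|E_A(b_nu_g^*)\|_2\to0$ for all $g\in\Gamma$ ([Po06a, Theorem 2.1 and Corollary 2.3]).
- If $A,B$ are Cartan subalgebras of a II$_1$ factor $M$ and $B\prec_MA$, then they are unitarily conjugate ([Po06c, Theorem A.1]).

**1.2 The ambient algebras.** From now on $\Gamma$ is countable and non-amenable. Give $\mathbb T=\mathbb R/2\pi\mathbb Z$ the Haar probability measure and $\mathbb R$ the standard Gaussian measure. Let $\Gamma$ act by the shift $(\gamma\omega)_s=\omega_{\gamma^{-1}s}$ on
$$\Omega=\mathbb T^\Gamma\times\mathbb R^\Gamma\times\mathbb T^\Gamma,\qquad\omega=(x,y,\theta),$$
and let $\sigma$ be the induced action on functions. Denote by $D=L^\infty(\mathbb T^\Gamma)$ the algebra of bounded functions of $x$. Inside $L^\infty(\Omega)\rtimes\Gamma$ we consider

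- $N=D\rtimes\Gamma$;
- $\tilde N$, generated by $N$ and the bounded functions of $y$;
- $\hat N$, generated by $N$ and the bounded functions of $\theta$.

For finitely supported $n\in\mathbb Z^\Gamma$, put $\chi_n(x)=\exp(\mathrm i\sum_sn_sx_s)$ and $|n|=\sum_s|n_s|$. The *local* elements form the $*$-algebra $\mathcal A_0=\operatorname{span}\{\chi_nu_g\}$. Let $\mathcal A\subset N$ be its norm closure. Let $\tilde{\mathcal A}\subset\tilde N$ be the C$^*$-algebra generated by $\mathcal A$ and the bounded functions of $y$. Note that $E_N(\tilde{\mathcal A})=\mathcal A$.

By a theorem of F. Weissler [We80], the Poisson multiplier $n\mapsto3^{-|n|/2}$ is a contraction from $L^{4/3}(\mathbb T)$ to $L^2(\mathbb T)$. This passes to products by Minkowski's inequality. So every trigonometric polynomial $f\in D$ satisfies
$$\sum_n3^{-|n|}|\hat f(n)|^2\le\|f\|_{4/3}^2\le\|f\|_1\|f\|_2.\tag{1.a}$$

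**1.3 Matrices.** An element $m=\sum_gm_gu_g$ of $L^\infty(\Omega)\rtimes\Gamma$ defines, for almost every $\omega$, an operator $m^\omega$ on $\ell^2(\Gamma)$ with entries
$$m^\omega(r,c)=m_{r^{-1}c}(r^{-1}\omega).$$
The map $m\mapsto(m^\omega)_\omega$ is a $*$-homomorphism, and $m^{\gamma\omega}(\gamma r,\gamma c)=m^\omega(r,c)$. Moreover $m_e(\omega)=m^\omega(e,e)$, so $\tau(m)=\int m^\omega(e,e)\,d\omega$. We often omit the superscript $\omega$.

If $m$ is local, there is a finite set $F\subset\Gamma$ such that each column $m^\omega\delta_c$ is supported in $cF$ and depends only on $(x_s)_{s\in cF}$.

**1.4 The deformation.** For $t\in\mathbb R$, define a trace preserving automorphism $\alpha_t$ of $\tilde N$ by
$$\alpha_t(f)(x,y)=f(x+ty,y),\qquad\alpha_t(u_g)=u_g .$$
It preserves $\tilde{\mathcal A}$, and $\|\alpha_t(m)-m\|_2\to0$ as $t\to0$. For $\operatorname{Re}z\ge0$, define a contraction $\Phi_z$ of $L^2(N)$ by
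$$\Phi_z(\chi_nu_g)=\exp\Big(-\frac z2\sum_sn_s^2\Big)\chi_nu_g .$$
Then $E_N(\alpha_t(m))=\Phi_{t^2}(m)$ for $m\in N$. Since $0\le\Phi_{t^2}\le1$ on $L^2(N)$, we get
$$\|\alpha_t(m)-m\|_2^2\le2\,\|\alpha_t(m)-E_N(\alpha_t(m))\|_2^2,\qquad m\in N.\tag{1.b}$$

**1.4.1 Lemma.** *If $|\arg z|\le\pi/4$, then $\Phi_z$ is a contraction of $L^4(N)$.*

*Proof.* Write $z=r\exp(\mathrm i\phi)$, and consider the analytic family $\zeta\mapsto\Phi_{r\exp(2\mathrm i\phi\zeta)}$ on the strip $0\le\operatorname{Re}\zeta\le1$. All its members are contractions of $L^2(N)$. When $\operatorname{Re}\zeta=0$ the parameter is positive, so they are contractions of $N$. Apply Stein's interpolation theorem at $\zeta=1/2$. $\blacksquare$

**1.5 Four Hilbert spaces.** Each of the following spaces carries two or four commuting unital $*$-representations $\pi_j$ of $N$, which we call its *legs*. The odd legs are linear and the even legs are conjugate linear.

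- $\mathcal H_1=L^2(N)$, with $\pi_1(m)\eta=m\eta$ and $\pi_2(m)\eta=\eta m^*$. We denote by $P$ the projection onto $\mathbb C1$.
- $\mathcal H_2=L^2(\tilde N)$, with $\pi_1(m)\eta=\alpha_1(m)\eta$ and $\pi_2(m)\eta=\eta m^*$.
- $\mathcal H_3=\mathcal H_1\otimes\mathcal H_1$, with legs $\pi_1,\pi_2$ on the first factor and $\pi_3,\pi_4$ on the second. It is contained in $\tilde{\mathcal H}_3=L^2(\tilde N)\otimes L^2(\tilde N)$, on which the legs are defined for all $m\in\tilde N$.
- $\mathcal H_4$, which is defined as follows.

Let $\tilde{\mathcal H}_4$ be the space of measurable functions $\eta(\omega;g_1,g_2,g_3,g_4)$ on $\Omega\times\Gamma^4$ which are invariant under the diagonal left action of $\Gamma$ and satisfy
$$\|\eta\|^2=\int_\Omega\sum_{g\in\Gamma^4,\ g_1=e}|\eta(\omega;g)|^2\,d\omega<\infty .$$
By invariance, the condition $g_1=e$ can be replaced by $g_j=e$ for any $j$. For $m\in L^\infty(\Omega)\rtimes\Gamma$, let $\pi_j(m)$ act in the variable $g_j$, by the matrix $m^\omega$ if $j$ is odd and by its entrywise conjugate if $j$ is even. Setting another variable equal to $e$ shows that $\|\pi_j(m)\|\le\|m\|$. We let $\mathcal H_4\subset\tilde{\mathcal H}_4$ be the subspace of functions which do not depend on $y$. It is invariant under every $\pi_j(\hat N)$.

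For $m\in N$, let $m^{(l)}=\prod_j\pi_j(m)\in\mathbb B(\mathcal H_l)$ be the product over all legs. For $l=4$ we allow $m\in\hat N$. The map $m\mapsto m^{(l)}$ is multiplicative and norm continuous. If $1_\Delta\in\mathcal H_4$ denotes the indicator function of $\{g_1=g_2=g_3=g_4\}$, which is a unit vector, then
$$\langle m^{(2)}1,1\rangle=\tau(\alpha_1(m)m^*),\qquad\langle m^{(3)}(1\otimes1),1\otimes1\rangle=\tau(m^*m)^2,\tag{1.c}$$
$$\langle m^{(4)}1_\Delta,1_\Delta\rangle=\sum_g\|m_g\|_4^4=\int\|m^\omega\delta_e\|_{\ell^4}^4\,d\omega.\tag{1.d}$$

**1.6 Normal vectors.** Identify $N$ with the central summand of $\mathcal A^{**}$ which supports $\tau$. Let $\pi$ be a linear or conjugate linear $*$-representation of $\mathcal A$. We denote by $\bar\pi$ the restriction to this summand of the normal extension of $\pi$ to $\mathcal A^{**}$. Thus $\bar\pi$ is a normal, possibly non-unital, representation of $N$ with range in $\pi(\mathcal A)''$.

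The range of $\bar\pi(1)$ consists of the *normal* vectors, those whose vector functional on $\mathcal A$ extends normally to $N$. If $\eta$ is normal and $m_n\in\mathcal A$ is a bounded sequence with $\|m_n-m\|_2\to0$, then $\pi(m_n)\eta\to\bar\pi(m)\eta$. The same remarks apply to $\tilde{\mathcal A}\subset\tilde N$.

## §2. Words in local elements

In this section we state Theorem D precisely and begin its proof.

**2.1 Definition.** A *system* is a finite family $a=(w_i,a_i)_{i\in I}$, with $w_i>0$ and $a_i\in(N)_1$, together with an involution $i\mapsto i^*$ of $I$, such that
$$w_{i^*}=w_i,\qquad a_{i^*}=a_i^*,\qquad\sum_iw_ia_i^*a_i\le1 .$$
It is *local* if all $a_i$ belong to $\mathcal A_0$. We put $T_l=\sum_iw_ia_i^{(l)}\in\mathbb B(\mathcal H_l)$ and
$$\rho(a)=\max\{\|T_1-P\|,\ \|T_2\|,\ \|T_3\|,\ \|T_4\|\}.$$
For $J=(i_1,\dots,i_k)\in I^k$, let $a_J=a_{i_k}\cdots a_{i_1}$ and $w_J=w_{i_1}\cdots w_{i_k}$. Finally, let
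$$Z_k=\sum_{J\in I^k}w_J\|a_J\|_4^4 .$$

Note that $T_l^k=\sum_Jw_Ja_J^{(l)}$. Also $Z_0=1$, and $Z_k\le\sum_Jw_J\|a_J\|_2^2\le1$.

**2.2 Theorem.** *Let $a$ be a local system and let $\rho>0$ satisfy $\rho(a)\le\rho$. Then $\lambda:=\limsup_kZ_k^{1/k}\le\sqrt{8\rho}$.*

**2.3 Notations.** Until the end of Section 4 we fix $a$ and $\rho$, and we assume by contradiction that
$$\lambda>\sqrt{8\rho}.\tag{2.a}$$
In particular $\rho<1/8$. The letter $C$ denotes constants which may depend on the system and on other fixed choices, but not on the length of a word or on a position in it. We write $\rho_1=\sqrt{2\rho}$ and
$$p_J=a_J^*a_J,\qquad f_J=E_D(p_J),\qquad d_k=\sum_{J\in I^k}w_Jp_J^2,\qquad h_k=\sum_{J\in I^k}w_Jf_J^2 .$$
Then $\tau(d_k)=Z_k$. Because of the involution, $d_k$ and $h_k$ do not change if $a_J^*a_J$ is replaced by $a_Ja_J^*$ in their definitions.

The first lemma says that $d_k$ does not concentrate on projections of exponentially small trace.

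**2.4 Lemma.** *We have*
$$\|h_k\|_4\le\|d_k\|_4\le\rho_1^k+\sum_{j=0}^{k-1}\rho_1^{k-1-j}Z_j .$$
*In particular, $\limsup_k\|d_k\|_4^{1/k}\le\lambda$.*

*Proof.* The first inequality holds because $0\le h_k\le E_D(d_k)$.

The map $T_1(m)=\sum_iw_ia_ima_i^*=\sum_iw_ia_i^*ma_i$ is completely positive and subunital. So $T_1-P$ has norm at most $2$ on $N$, and at most $\rho$ on $L^2(N)$. By interpolation it has norm at most $\rho_1$ on $L^4(N)$. Since $a_ia_i^*\le1$,
$$0\le d_{k+1}=\sum_{i,J}w_iw_J\,a_i^*p_Ja_ia_i^*p_Ja_i\le T_1(d_k).$$
Hence $\|d_{k+1}\|_4\le Z_k+\rho_1\|d_k\|_4$. The lemma follows by induction, using $d_0=1$ and $\rho_1<\lambda$. $\blacksquare$

## §3. Decay of the diagonal

Here we use the bounds on $T_3$ and $T_4$ to show that $h_k$ decays at a strictly faster rate than $d_k$.

**3.1 Proposition.** $\limsup_k\|h_k\|_2^{1/k}<\lambda$.

*Proof.* Each $f_J$ is a non-negative trigonometric polynomial. Put $\nu_k(n)=\sum_{J\in I^k}w_J|\hat f_J(n)|^2$, so that $\|h_k\|_1=\sum_n\nu_k(n)$. We estimate the low and the high frequencies separately.

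*Claim 1.* $\sum_n3^{-|n|}\nu_k(n)\le\rho^{k/2}$.

*Proof of claim 1.* By (1.c), $\sum_Jw_J\|f_J\|_1^2=\langle T_3^k(1\otimes1),1\otimes1\rangle\le\rho^k$. Also $\sum_Jw_J\|f_J\|_2^2\le Z_k\le1$. Now apply (1.a) and the Cauchy–Schwarz inequality. $\square$

*Claim 2.* There is $\beta>1$ such that $\limsup_k\big(\sum_n\beta^{|n|}\nu_k(n)\big)^{1/k}\le\lambda$.

*Proof of claim 2.* We move $x$ slightly into the complex domain. For $\varepsilon>0$, let $\xi_s=\varepsilon\exp(\mathrm i\theta_s)$. The substitutions $x\mapsto x+\xi$ and $x\mapsto x+\bar\xi$ in the Fourier coefficients define algebra homomorphisms $m\mapsto m^+$ and $m\mapsto m^-$ from $\mathcal A_0$ to $\hat N$. They satisfy $(m^*)^+=(m^-)^*$, and $m^\pm\to m$ in norm as $\varepsilon\to0$. Fix $\varepsilon$ so that, for both signs and all $i$,
$$\|a_i^\pm-a_i\|\le\tfrac14,\qquad\sum_iw_ia_i^\pm(a_i^\pm)^*\le2,\qquad\Big\|\sum_iw_i(a_i^\pm)^{(4)}\Big\|\le2\rho.\tag{3.a}$$

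Let $\beta=\int_{\mathbb T}\exp(-2\varepsilon\sin\phi)\,d\phi>1$. Jensen's inequality and the symmetry of the sine give $\int_{\mathbb T}\exp(-2q\varepsilon\sin\phi)\,d\phi\ge\beta^{|q|}$ for $q\in\mathbb Z$. Therefore
$$\sum_n\beta^{|n|}\nu_k(n)\le\sum_Jw_J\|f_J^+\|_2^2.\tag{3.b}$$

To estimate the right side, we pass from $f_J$ to $f_J^+$ one letter at a time. In the notation of 1.3, $f_J=\langle a_J\delta_e,a_J\delta_e\rangle$ and $f_J^+=\langle a_J^+\delta_e,a_J^-\delta_e\rangle$.

For $0\le j\le k$, split $J$ into $J'=(i_1,\dots,i_j)$ and $J''=(i_{j+1},\dots,i_k)$, and put $v_j^\pm=a_{J'}^\pm\delta_e$. The function $\langle p_{J''}v_j^+,v_j^-\rangle$ equals $f_J$ for $j=0$ and $f_J^+$ for $j=k$. Taking successive differences gives
$$f_J^+=f_J+\sum_{j=1}^k(G_{J,j}+G'_{J,j}),\tag{3.c}$$
where
$$G_{J,j}=\langle(a_{i_j}^+-a_{i_j})v_{j-1}^+,\ p_{J''}v_j^-\rangle,\qquad G'_{J,j}=\langle p_{J''}a_{i_j}v_{j-1}^+,\ (a_{i_j}^--a_{i_j})v_{j-1}^-\rangle .$$
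We will show that
$$\sum_Jw_J\big(\|G_{J,j}\|_2^2+\|G'_{J,j}\|_2^2\big)\le Ck\,(8\rho)^{j/2}\|d_{k-j}\|_2.\tag{3.d}$$

Let $F$ be a finite set as in 1.3 which works for all the $a_i$. Put $b=a_{i_j}^+-a_{i_j}$, and write $G_{J,j}$ as the finite sum $\sum_{c\in\Gamma}G_c$, where
$$G_c=v_{j-1}^+(c)\,\langle b\delta_c,\ p_{J''}v_j^-\rangle .$$
Fix $x$ and regard the $\xi_s$ as complex variables. The entries of $a_i^+$, and the conjugates of the entries of $a_i^-$, are entire functions of at most $|F|$ of these variables. The matrix $p_{J''}$ does not depend on $\xi$. So $G_c$ is entire, and each monomial in its Taylor series involves at most $2k|F|$ distinct variables.

Moreover, $G_c$ vanishes when $\xi_s=0$ for all $s\in cF$. Thus each of its monomials involves some $\xi_s$ with $s\in cF$. It follows that a given monomial occurs in $G_c$ for at most $2k|F|^2$ values of $c$. Distinct monomials are orthogonal as functions of $\theta$. Applying Cauchy–Schwarz to each coefficient, we get
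$$\int|G_{J,j}|^2\,d\theta\le2k|F|^2\int\sum_c|G_c|^2\,d\theta\le2k|F|^2\int\|v_{j-1}^+\|_{\ell^4}^2\,\|p_{J''}v_j^-\|_{\ell^2}^2\,d\theta .$$
The last step uses $|v_{j-1}^+(c)|\le\|v_{j-1}^+\|_{\ell^4}$ and $\|b\|\le1$.

Now integrate over $x$, sum over $J''$, and apply Cauchy–Schwarz in $(J',\omega)$. This yields
$$\sum_Jw_J\|G_{J,j}\|_2^2\le Ck\Big(\sum_{J'}w_{J'}\int\|v_{j-1}^+\|_{\ell^4}^4\Big)^{1/2}\Big(\sum_{J'}w_{J'}\int\langle d_{k-j}v_j^-,v_j^-\rangle^2\Big)^{1/2}.$$
By (1.d) and (3.a), the first sum on the right is at most $(\sum_iw_i)(2\rho)^{j-1}$. For the second, (3.a) gives $\|v_j^-\|_{\ell^2}^2\le2^j$ and $\sum_{J'}w_{J'}a_{J'}^-(a_{J'}^-)^*\le2^j$. So it is at most
$$2^j\sum_{J'}w_{J'}\int\|d_{k-j}v_j^-\|_{\ell^2}^2=2^j\,\tau\Big(d_{k-j}^2\sum_{J'}w_{J'}a_{J'}^-(a_{J'}^-)^*\Big)\le4^j\|d_{k-j}\|_2^2 .$$
This proves (3.d) for $G_{J,j}$.

For $G'_{J,j}$, use the entire functions
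$$G'_c=\overline{v_{j-1}^-(c)}\,\langle p_{J''}a_{i_j}v_{j-1}^+,\ (a_{i_j}^--a_{i_j})\delta_c\rangle .$$
The same estimates apply, with $v_{j-1}^-$ in place of $v_{j-1}^+$ and $a_{i_j}v_{j-1}^+$ in place of $v_j^-$.

By (2.a) and Lemma 2.4, for each $\lambda'>\lambda$ the right side of (3.d) is at most $Ck\lambda'^k$. We also have $\sum_Jw_J\|f_J\|_2^2\le Z_k$. So (3.c) gives $\sum_Jw_J\|f_J^+\|_2^2\le Ck^3\lambda'^k$, and the claim follows from (3.b). $\square$

Choose $\kappa\in(0,1)$ with $\beta^{1-\kappa}=3^\kappa$. Hölder's inequality and the two claims give
$$\limsup_k\|h_k\|_1^{1/k}\le\lambda^{1-\kappa}\rho^{\kappa/2}<\lambda .$$
Since $\|h_k\|_2\le\|h_k\|_1^{1/3}\|h_k\|_4^{2/3}$, Lemma 2.4 finishes the proof. $\blacksquare$

## §4. A gradient estimate

We now complete the proof of Theorem 2.2 by differentiating words along $\alpha_t$.

Define $\partial:\mathcal A_0\to L^4(\tilde N)$ by $\partial(\chi_nu_g)=\mathrm i\,(\sum_sn_sy_s)\chi_nu_g$. This is a derivation, and $\frac d{dt}\alpha_t(m)=\alpha_t(\partial m)$ in $L^4(\tilde N)$. Hence
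$$\|\Phi_{t^2}(m)-m\|_4\le\|\alpha_t(m)-m\|_4\le|t|\,\|\partial m\|_4.\tag{4.a}$$
Since $y_s=u_sy_eu_s^*$, each $\partial m$ is a finite linear combination of elements $vy_ev'$, where $v,v'\in\mathcal A_0$ are unitaries normalizing $D$.

**4.1 Lemma.** *Let $m,m'\in\mathcal A_0$, and put $p=m^*m$ and $q=m'm'^*$. Then*
$$\|my_em'\|_4^4\le2\tau\big(E_D(p)^2q^2\big)+\tau\big(p^2E_D(q)^2\big).$$

*Proof.* The left side equals $\tau(y_ep\,y_eq\,y_ep\,y_eq)$. The matrix of $y_e$ is diagonal, with entries $(y_r)_{r\in\Gamma}$. These are independent standard Gaussian variables, independent of $p$ and $q$. Wick's formula gives three terms:
$$\tau\big(E_D(p)qE_D(p)q\big)+\tau\big(pE_D(q)pE_D(q)\big)+\int\sum_rp(e,r)^2q(r,e)^2\,dx .$$
Since $p\ge0$, we have $|p(e,r)|^2\le p(e,e)p(r,r)$. So the modulus of the third term is at most the first term. Finally, $\tau(bcbc)\le\tau(b^2c^2)$ for self-adjoint $b,c$. $\blacksquare$

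*Proof of Theorem 2.2.* By Proposition 3.1 we can choose $\rho_1<\lambda_0<\lambda_1<\lambda$ such that $\|h_j\|_2\le C\lambda_0^j$ for all $j$. The sequence $Z_k\lambda_1^{-k}$ is unbounded. So there are infinitely many $k$ such that
$$Z_j\le\lambda_1^{j-k}Z_k\quad\text{for all }0\le j\le k.\tag{4.b}$$
We consider only such $k$. Taking $j=0$ gives $Z_k\ge\lambda_1^k$, and Lemma 2.4 gives
$$\|d_j\|_2\le C\lambda_1^{j-k}Z_k\quad\text{for all }0\le j\le k.\tag{4.c}$$
On families $(m_J)_{J\in I^k}$ in $L^4(\tilde N)$ we use the norm $|||m_J|||=(\sum_Jw_J\|m_J\|_4^4)^{1/4}$. Thus $|||a_J|||=Z_k^{1/4}$.

*Claim.* $|||\partial a_J|||\le CZ_k^{1/4}$.

*Proof of the claim.* By the Leibniz rule, $\partial a_J=\sum_{j=1}^kR_{J,j}$, where
$$R_{J,j}=(a_{i_k}\cdots a_{i_{j+1}})\,\partial a_{i_j}\,(a_{i_{j-1}}\cdots a_{i_1}).$$
Expand $\partial a_{i_j}$ into finitely many terms $vy_ev'$. To each term apply Lemma 4.1, with $m=a_{i_k}\cdots a_{i_{j+1}}v$ and $m'=v'a_{i_{j-1}}\cdots a_{i_1}$. Then take the weighted sum over all indices other than $i_j$. As $v$ and $v'$ normalize $D$, the result is at most
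$$2\tau(v^*h_{k-j}v\cdot v'd_{j-1}v'^*)+\tau(v^*d_{k-j}v\cdot v'h_{j-1}v'^*).$$
Summing over $i_j$ and using (4.c), we get
$$|||R_{J,j}|||^4\le C\big(\|h_{k-j}\|_2\|d_{j-1}\|_2+\|d_{k-j}\|_2\|h_{j-1}\|_2\big)\le CZ_k\Big(\big(\tfrac{\lambda_0}{\lambda_1}\big)^{k-j}+\big(\tfrac{\lambda_0}{\lambda_1}\big)^{j}\Big).$$
The claim follows by taking fourth roots and summing over $j$. $\square$

Consider the entire function $H(z)=(\Phi_z(a_J))_{J\in I^k}$. We have three estimates for it.

- By the claim and (4.a), there is $z_0\in(0,1)$, independent of $k$, with $|||H(z_0)|||\ge\frac12Z_k^{1/4}$.
- By Lemma 1.4.1, $|||H(z)|||\le Z_k^{1/4}$ when $|\arg z|\le\pi/4$.
- For real $z\ge1$ we have $\|\Phi_z(a_J)\|_4^4\le\|\Phi_z(a_J)\|_2^2\le\langle\Phi_1(a_J),a_J\rangle$. So (1.c) gives $|||H(z)|||^4\le\langle T_2^k1,1\rangle\le\rho^k$.

Let $\kappa>0$ be the harmonic measure of the slit $[1,\infty)$, seen from $z_0$, in the domain $\{|\arg z|<\pi/4\}\setminus[1,\infty)$. It does not depend on $k$. The function $\log|||H|||$ is subharmonic and bounded above on this domain, so the two constants theorem gives
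$$\tfrac12Z_k^{1/4}\le Z_k^{(1-\kappa)/4}\rho^{\kappa k/4}.$$
Hence $\lambda_1^k\le Z_k\le16^{1/\kappa}\rho^k$ for infinitely many $k$. This contradicts $\lambda_1>\rho_1>\rho$. $\blacksquare$

## §5. Local approximation of the normalizer

In this section we use an abelian subalgebra to construct local systems whose words have large $L^4$-norm. We also identify the only obstruction to making $\rho(a)$ small.

**5.1 Notations.** Let $\Gamma\curvearrowright X$, $A$ and $M$ be as in Theorem A. Every Bernoulli action is a quotient of $\Gamma\curvearrowright\mathbb T^\Gamma$. So we can view $A$ as a $\Gamma$-invariant subalgebra of $D$, and $M$ as a subalgebra of $N$. Fix a regular abelian von Neumann subalgebra $B\subset M$, and let $\mathcal G$ be the group of unitaries of $M$ which normalize $B$.

Let $\mathcal K_l$ be the Hilbert space of the universal representation of the C$^*$-algebra $\mathbb B(\mathcal H_l)$. Thus a bounded net in $\mathbb B(\mathcal H_l)$ converges to an element of $\mathbb B(\mathcal H_l)$ in the weak operator topology of $\mathcal K_l$ if and only if it does so weakly in the Banach space sense.

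The legs give commuting representations $\pi_j$ of $\mathcal A$ on $\mathcal K_l$. With the notation of 1.6, put
$$m^{[l]}=\prod_j\bar\pi_j(m)\in\mathbb B(\mathcal K_l),\qquad m\in N .$$
For a finite partition of unity $\mathcal P$ by projections of $B$, the operator $\Pi_{\mathcal P}=\sum_{p\in\mathcal P}p^{[l]}$ is a projection. We call $\zeta\in\mathcal K_l$ *invariant* if
$$u^{[l]}\zeta=\zeta\ \text{ for all }u\in\mathcal G,\qquad\Pi_{\mathcal P}\zeta=\zeta\ \text{ for all }\mathcal P .$$
Taking $u=1$ shows that an invariant vector is normal for each leg.

**5.2 Proposition.** *Assume that the space of invariant vectors equals $P\mathcal K_1$ for $l=1$, and is zero for $l=2,3,4$. Then for every $\rho>0$ there is a local system $a$ with $\rho(a)<\rho$ and $Z_k\ge16^{-k}$ for all even $k$.*

*Proof.* Let $\mathcal S$ be the set of elements $pu$, with $p\in B$ a projection and $u\in\mathcal G$. Since $B$ is abelian, $\mathcal S$ is a set of partial isometries closed under products and adjoints.

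Call a system $(w_i,a_i)$ *admissible* if all $a_i$ belong to $\mathcal A$ and there is a system $(w_i,b_i)$, with the same weights and involution, such that
$$b_i\in\mathcal S\quad\text{and}\quad\sum_iw_i\tau(a_ib_i^*)>\tfrac12 .$$
The sum is real because of the involution.

*Claim 1.* An admissible system satisfies $Z_k\ge16^{-k}$ for even $k$.

*Proof of claim 1.* The operator $S\eta=\sum_iw_ia_i\eta b_i^*$ on $L^2(N)$ is self-adjoint. For even $k$, Jensen's inequality gives
$$\sum_Jw_J\tau(a_Jb_J^*)=\langle S^k1,1\rangle\ge\langle S1,1\rangle^k\ge2^{-k}.$$
Each $b_J$ is a partial isometry, so $\sum_Jw_J\|b_J\|_{4/3}^{4/3}=\sum_Jw_J\tau(b_J^*b_J)\le1$. By Hölder's inequality, $2^{-k}\le Z_k^{1/4}$. $\square$

Let $\mathcal C\subset\bigoplus_l\mathbb B(\mathcal H_l)$ be the set of quadruples $(T_1,\dots,T_4)$ coming from admissible systems. It is convex, since we can take disjoint unions of systems and rescale the weights. Let $\overline{\mathcal C}$ be its closure in the weak operator topology of $\bigoplus_l\mathcal K_l$. Below, $U_u=\bigoplus_lu^{[l]}$, and $\Pi_{\mathcal P}$ also acts on this direct sum.

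*Claim 2.* For every $\mathcal P$ and every finitely supported probability measure $\nu$ on $\mathcal G$,
$$\Pi_{\mathcal P}\Big(\tfrac12\sum_u\nu(u)(U_u+U_u^*)\Big)\Pi_{\mathcal P}\in\overline{\mathcal C}.$$

*Proof of claim 2.* Write $\mathcal P=\{p_1,\dots,p_n\}$ and view $N$ inside $\mathcal A^{**}$ as in 1.6. By Kaplansky's density theorem in $\mathcal A^{**}$, there is a bounded net of self-adjoint elements $h\in\mathcal A$ converging $\sigma$-strongly to $\sum_rrp_r$. Likewise, for $u\in\operatorname{supp}\nu$, there are contractions $v_u\in\mathcal A$ converging $\sigma$-strongly$^*$ to $u$. We omit the index of the nets.

Let $\phi_r:\mathbb R\to[0,1]$ be continuous and supported in $(r-\frac12,r+\frac12)$, with $\phi_r(r)=1$. Then $c_r=\phi_r(h)$ satisfies $\sum_rc_r^2\le1$ and $c_r\to p_r$.

Consider the family formed by the elements $c_rv_uc_{r'}$ together with a second copy formed by their adjoints, each with weight $\nu(u)/2$. It is a system. Its members converge in $\mathcal A^{**}$, hence also in $\|\cdot\|_2$, to the elements $p_rup_{r'}\in\mathcal S$ and their adjoints. Since $\sum_{r,r'}\|p_rup_{r'}\|_2^2=1$, the system is eventually admissible.

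For each leg, $\pi_j(c_rv_uc_{r'})\to\bar\pi_j(p_rup_{r'})$ strongly$^*$ on $\mathcal K_l$. So the associated quadruples converge to the operator in the claim. $\square$

The map $u\mapsto U_u$ is a unitary representation of $\mathcal G$ on the range of $U_1$. By the mean ergodic theorem of Alaoglu and Birkhoff, the projection $Q$ onto its fixed vectors lies in the weakly closed convex hull of the $U_u$. Claim 2 then gives $\Pi_{\mathcal P}Q\Pi_{\mathcal P}\in\overline{\mathcal C}$.

As $\mathcal P$ is refined, the projections $\Pi_{\mathcal P}$ decrease to a projection $\Pi$. Since $\mathcal G$ permutes the partitions, $\Pi$ commutes with every $U_u$, and hence with $Q$. So $\overline{\mathcal C}$ contains $\Pi Q$, which is the projection onto the invariant vectors. By hypothesis, $\Pi Q=(P,0,0,0)$.

This operator belongs to $\bigoplus_l\mathbb B(\mathcal H_l)$. It therefore lies in the Banach space weak closure of the convex set $\mathcal C$, and hence in its norm closure. Thus some admissible system has $\rho(a)<\rho$.

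Finally, approximate the $a_i$ in norm by local elements $a_i'$. Replace $a_i$ by $\frac12(a_i'+(a'_{i^*})^*)$, and multiply all of these by a scalar slightly less than $1$. We obtain a local admissible system which still has $\rho(a)<\rho$. Claim 1 finishes the proof. $\blacksquare$

## §6. Invariant vectors

We keep the notations 5.1. Our goal is to verify the hypothesis of Proposition 5.2 when $B\nprec_MA$. For the spaces with two legs, only the regularity of $B$ is needed.

**6.1 Lemma.** *The space of invariant vectors equals $P\mathcal K_1$ for $l=1$, and is zero for $l=2$. Moreover, $M'\cap N=\mathbb C1$.*

*Proof.* Put $t=0$ if $l=1$, and $t=1$ if $l=2$. Let $\zeta$ be an invariant unit vector. The identity $\bar\pi_1(m)\zeta=\bar\pi_2(m^*)\zeta$ holds for $m\in\mathcal G$. By linearity and normality it holds for all $m\in M$. So $u^{[l]}\zeta=\zeta$ for every unitary $u\in M$.

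Let $P_\Gamma,P_g\in\mathbb B(\mathcal H_l)$ be the projections onto $L^2(L(\Gamma))$ and $\mathbb Cu_g$. The Koopman representation of a Bernoulli action on functions of mean zero embeds in a multiple of the regular representation. By Fell's absorption principle, so does the representation $g\mapsto u_g^{(l)}=\operatorname{Ad}u_g$ on $(1-P_\Gamma)\mathcal H_l$. As $\Gamma$ is non-amenable, some finite average of the operators $u_g^{(l)}(1-P_\Gamma)$ has norm less than $1$. Hence $P_\Gamma\zeta=\zeta$.

For $f\in C(\mathbb T^\Gamma)$, the operator $P_\Gamma f^{(l)}P_\Gamma$ is diagonal in the basis $(u_g)$. Its entries $\tau(\alpha_t(f)\sigma_g(f)^*)$ tend to $|\tau(f)|^2$ as $g\to\infty$, by mixing. With $c_g=\|P_g\zeta\|^2$, we deduce that
$$\langle f^{[l]}\zeta,\zeta\rangle=\sum_gc_g\,\tau(\alpha_t(f)\sigma_g(f)^*)+\Big(1-\sum_gc_g\Big)|\tau(f)|^2 .$$
By normality, this formula holds for all $f\in D$.

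Take for $f$ a Haar unitary which generates $A$. The left side is then $1$. So $\sum_gc_g=1$, and $\alpha_t(f)=\sigma_g(f)$ whenever $c_g>0$. For $t=1$ this is impossible, because $\|E_N(\alpha_1(f))\|_2<1$. For $t=0$, freeness forces $g=e$, so $P\zeta=\zeta$.

Conversely, let $\zeta\in P\mathcal K_1$ be a unit vector. Its state on $\mathbb B(\mathcal H_1)$ is the vector state of $1$. So $\zeta$ is normal, and $\bar\pi_1(m)\zeta=\bar\pi_2(m^*)\zeta$ for all $m\in N$. Hence $m^{[1]}\zeta=\bar\pi_1(mm^*)\zeta$, and $\zeta$ is invariant.

Finally, an element of $M'\cap N$ is an invariant vector in the subrepresentation $\mathcal H_1\subset\mathcal K_1$, so it is a scalar. $\blacksquare$

The spaces with four legs can have invariant vectors. For instance, $1_\Delta$ is invariant when $B=A$. The next result shows that any such vector makes $B$ behave like $A$, which commutes with $\alpha_t(A)$.

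**6.2 Proposition.** *Assume that $\mathcal K_3$ or $\mathcal K_4$ contains a non-zero invariant vector. Then*
$$\lim_{t\to0}\ \sup_{b,b'\in(B)_1}\|[\alpha_t(b'),b]\|_2=0.\tag{6.a}$$

*Proof.* Let $\zeta\in\mathcal K_l$ be an invariant unit vector, where $l\in\{3,4\}$. Let $R$ be the projection of $\tilde{\mathcal H}_l$ onto $\mathcal H_l$, given by integration over $y$. Let $V_t$ be the unitary of $\tilde{\mathcal H}_l$ given by the substitution $x\mapsto x+ty$. When $l=3$, both operations are performed in each tensor factor. For $m\in\tilde{\mathcal A}$ we have
$$V_t\pi_j(m)V_t^*=\pi_j(\alpha_t(m)),\qquad R\pi_j(m)R=\pi_j(E_N(m))R .$$
Also, $R$ commutes with $\pi_j(\mathcal A)$. The operator $RV_tR$ is a Fourier multiplier in $x$ with values in $[0,1]$, so it is a positive contraction.

We work in the GNS representation of the state $T\mapsto\langle RTR\,\zeta,\zeta\rangle$ of $\mathbb B(\tilde{\mathcal H}_l)$, and denote its cyclic vector again by $\zeta$. Then $R\zeta=\zeta$. The cyclic representation of $\mathbb B(\mathcal H_l)$ generated by $\zeta$ is unchanged, so $\zeta$ still satisfies the relations of 5.1.

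Each leg defines through $\zeta$ a normal state of $N$ (after complex conjugation, for the even legs). This state is invariant under $\operatorname{Ad}\mathcal G$. Its density is therefore affiliated with $M'\cap N=\mathbb C1$, so the state is $\tau$. Putting $\zeta_t=V_t\zeta$, we get
$$\|\pi_j(m)\zeta_t\|=\|m\|_2\quad\text{for all }m\in\tilde{\mathcal A},\ t\in\mathbb R\text{ and all }j.\tag{6.b}$$

Let $\mathcal L$ be the space of vectors which are normal for all four legs with respect to $\tilde{\mathcal A}\subset\tilde N$. It contains every $\zeta_t$, and it is invariant under $V_t$ and $\pi_j(\tilde{\mathcal A})$. On $\mathcal L$ the legs extend to commuting normal representations of $\tilde N$. By 1.6 these extensions agree with $\bar\pi_j$ on $N$, so we denote them by the same symbol. Then (6.b), and the relation $V_t\bar\pi_j(m)=\bar\pi_j(\alpha_t(m))V_t$ on $\mathcal L$, hold for all $m\in\tilde N$.

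*Claim.* $\|\zeta_t-\zeta\|\to0$ as $t\to0$.

*Proof of the claim.* For $u\in\mathcal G$, the vector $\zeta_t$ is fixed by $\prod_j\bar\pi_j(\alpha_t(u))$. Changing one leg at a time and using (6.b) gives
$$\|u^{[l]}\zeta_t-\zeta_t\|\le4\|\alpha_t(u)-u\|_2\to0.\tag{6.c}$$

Let $\psi$ be any weak$^*$ limit point, as $t\to0$, of the vector states of the $\zeta_t$. Let $T$ be an operator commuting with $\pi_j(\mathcal A)$ for $j=2,3,4$. For $u\in\mathcal G$, put $W=\prod_{j\ge2}\bar\pi_j(u)$. Then $W^*$ commutes with $T$, and (6.c) gives
$$\psi(T\bar\pi_1(u))=\psi(TW^*)=\psi(W^*T)=\psi(\bar\pi_1(u)T).$$
By (6.b), the equality of the two outer terms extends from the span of $\mathcal G$ to all of $M$. Applying it to $u_g$ and to the operator $T\pi_1(u_g)^*$, we get
$$\psi\big(\pi_1(u_g)T\pi_1(u_g)^*\big)=\psi(T),\qquad g\in\Gamma.\tag{6.d}$$

Suppose first that $l=4$. Decompose $L^2(\mathbb R^\Gamma)=\bigoplus_S\bigotimes_{s\in S}(L^2(\mathbb R)\ominus\mathbb C1)$, where $S$ runs over the finite subsets of $\Gamma$. Let $Q_S$ be the corresponding projections, acting in the variable $y$. For $f\in\ell^\infty(\Gamma)$, define $\Psi(f)\in\mathbb B(\tilde{\mathcal H}_4)$ by
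$$(\Psi(f)\eta)(\,\cdot\,;g_1,\dots,g_4)=\sum_{S\neq\emptyset}\Big(\frac1{|S|}\sum_{s\in S}f(g_1^{-1}s)\Big)Q_S\,\eta(\,\cdot\,;g_1,\dots,g_4).$$
This formula respects the diagonal action of $\Gamma$. The map $\Psi$ is positive, and $\Psi(1)=1-R$. Its range commutes with $\pi_j(\mathcal A)$ for $j\ge2$, since these operators involve neither $y$ nor $g_1$. Finally, $\pi_1(u_g)$ replaces $g_1$ by $g_1g$, so
$$\pi_1(u_g)\Psi(f)\pi_1(u_g)^*=\Psi(f(g^{-1}\,\cdot\,)).$$
By (6.d), $\psi\circ\Psi$ is a left invariant positive functional on $\ell^\infty(\Gamma)$. It vanishes because $\Gamma$ is non-amenable. Thus $\psi(1-R)=0$.

If $l=3$, identify $L^2(\tilde N)$ with the space of diagonally invariant functions of $(x,y;g_1,g_2)$, through $m\mapsto m^\omega(g_1,g_2)$. The same formula defines $\Psi$ on the first tensor factor. If $e_N$ is the projection onto $L^2(N)$, we obtain $\psi((1-e_N)\otimes1)=0$. Using the third leg and the second tensor factor, we obtain $\psi(1\otimes(1-e_N))=0$. So again $\psi(1-R)=0$.

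Since $\psi$ was an arbitrary limit point, $\|R\zeta_t\|\to1$. As $0\le RV_tR\le1$, we conclude that $\langle\zeta_t,\zeta\rangle\ge\|RV_tR\,\zeta\|^2\to1$. $\square$

If $p\in B$ is a projection, then $\zeta$ is fixed by $p^{[l]}+(1-p)^{[l]}$. So $\bar\pi_j(p)\zeta=p^{[l]}\zeta$ does not depend on $j$. Consequently,
$$\bar\pi_1(b)\zeta=\bar\pi_2(b^*)\zeta=\bar\pi_3(b)\zeta,\qquad b\in B.\tag{6.e}$$

Let $b,b'\in(B)_1$ and put $c=\alpha_t(b')$. Applying $V_t$ to (6.e) gives $\bar\pi_1(c)\zeta_t=\bar\pi_3(c)\zeta_t$. Hence $\|(\bar\pi_1(c)-\bar\pi_3(c))\zeta\|\le2\|\zeta_t-\zeta\|$. Since the legs commute, (6.e) also gives
$$\bar\pi_1([c,b])\zeta=\big(\bar\pi_2(b^*)-\bar\pi_1(b)\big)\big(\bar\pi_1(c)-\bar\pi_3(c)\big)\zeta .$$
By (6.b), $\|[c,b]\|_2\le4\|\zeta_t-\zeta\|$. The claim now implies (6.a). $\blacksquare$

**6.3 Proposition.** *If (6.a) holds, then $B\prec_MA$.*

*Proof.* Suppose not, and choose unitaries $b_n\in B$ as in 1.1. Put $\mathcal E=L^2(\tilde N)\ominus L^2(N)$. This space is the closed span of the vectors $\phi m$, where $m\in N$ and $\phi$ is a bounded function of finitely many $y_s$ with mean zero. For two such vectors,
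$$|\langle b_n\phi mb_n^*,\phi'm'\rangle|\le\|m\|\,\|m'\|\,\|E_N(\phi'^*b_n\phi)\|_2 ,$$
and
$$E_N(\phi'^*b_n\phi)=\sum_g\tau(\phi'^*\sigma_g(\phi))\,E_A(b_nu_g^*)u_g .$$
Only finitely many of the scalars $\tau(\phi'^*\sigma_g(\phi))$ are non-zero, so this sum tends to $0$ in $\|\cdot\|_2$. Thus $b_n\eta b_n^*\to0$ weakly for all $\eta\in\mathcal E$. In particular,
$$\|\eta\|_2\le\sup_n\|[\eta,b_n]\|_2,\qquad\eta\in\mathcal E.\tag{6.f}$$

Fix $t>0$ for which the supremum in (6.a) is at most $\frac1{16}$. For $m\in N$, put $\delta(m)=\alpha_t(m)-E_N(\alpha_t(m))\in\mathcal E$. The projection onto $\mathcal E$ is $N$-bimodular, so (6.f) gives $\|\delta(b)\|_2\le\frac1{16}$ for $b\in(B)_1$. By (1.b), $\|\alpha_t(b)-b\|_2\le\frac18$ for $b\in(B)_1$.

Let $u\in\mathcal G$ and put $b_n'=ub_nu^*\in B$. From $\alpha_t(u)\alpha_t(b_n)=\alpha_t(b_n')\alpha_t(u)$ we get $\|\alpha_t(u)b_n-b_n'\alpha_t(u)\|_2\le\frac14$. Hence $\|[u^*\delta(u),b_n]\|_2\le\frac14$. By (6.f) and (1.b),
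$$\|\alpha_t(u)-u\|_2\le\tfrac12\quad\text{for all }u\in\mathcal G .$$

Let $v$ be the element of minimal $\|\cdot\|_2$-norm in the closed convex hull of $\{\alpha_t(u)u^*\mid u\in\mathcal G\}$. Then $v\ne0$ and $\alpha_t(u)v=vu$ for $u\in\mathcal G$. Since $B$ is regular, $\alpha_t(m)v=vm$ for all $m\in M$.

In particular, $v$ commutes with all $u_g$. As in the proof of Lemma 6.1, this forces $v\in L(\Gamma)$. Choose $g$ with $\tau(vu_g^*)\ne0$. Comparing Fourier coefficients gives $\alpha_t(f)=\sigma_g(f)$ for all $f\in A$. This is impossible, because $\|\Phi_{t^2}(f)\|_2<\|f\|_2$ when $f$ is not a scalar. $\blacksquare$

## §7. Uniqueness of Cartan subalgebras and W$^*$-superrigidity

*Proof of Theorem A.* Let $B\subset M$ be regular and abelian, and suppose that $B\nprec_MA$. By Propositions 6.2 and 6.3, the spaces $\mathcal K_3$ and $\mathcal K_4$ have no non-zero invariant vectors. Together with Lemma 6.1, this verifies the hypothesis of Proposition 5.2.

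We obtain a local system with $\rho(a)<10^{-4}$ and $\limsup_kZ_k^{1/k}\ge\frac1{16}$. Since $\sqrt{8\cdot10^{-4}}<\frac1{16}$, this contradicts Theorem 2.2. Therefore $B\prec_MA$.

The action is free and mixing, so $M$ is a II$_1$ factor with Cartan subalgebra $A$. If $B$ is also a Cartan subalgebra, it is unitarily conjugate to $A$ by 1.1. $\blacksquare$

*Proof of Corollary B.* Suppose that $L^\infty(Y)\rtimes\Lambda\cong M^t$. Amplifying the Cartan inclusion of $L^\infty(Y)$ by $1/t$ gives a Cartan subalgebra of $M$ whose equivalence relation is $\mathcal R(\Lambda\curvearrowright Y)^{1/t}$. By Theorem A, this subalgebra is conjugate to $A$. So the two equivalence relations are isomorphic, by [FM77]. The converse implication also follows from [FM77].

D. Gaboriau proved that the $\ell^2$-Betti numbers of the orbit relation of a free p.m.p. action are those of the group, and that $\beta_n^{(2)}(\mathcal R^t)=\beta_n^{(2)}(\mathcal R)/t$ [Ga02]. This gives the remaining assertions. $\blacksquare$

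*Proof of Corollary C.* The first assertion is the case $t=1$ of Corollary B.

If $\Gamma$ is non-amenable and inner amenable, then every cocycle of $\Gamma\curvearrowright[0,1]^\Gamma$ with values in a countable group is cohomologous to a homomorphism [TD20, Corollary 12]. A free weakly mixing action with this property is OE-superrigid when $\Gamma$ has no non-trivial finite normal subgroups [Po07, Theorem 5.6]. So the second assertion follows from the first. $\blacksquare$
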